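\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{remark*}{Remark}

\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\bL}{\mathbf L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Homogeneous Ricci solitons as cosmological attractors}
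\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that homogeneous expanding Ricci solitons are attractors for Einstein's equations coupled to a scalar field with exponential potential. Every solvsoliton on a compact solvmanifold, in any dimension, generates a self-similar spacetime. When the exponent of the potential lies in an interval just beyond the range of accelerated expansion, this spacetime is nonlinearly stable to the future, with no symmetry imposed. The same holds for solitons on nilmanifold bundles over locally symmetric spaces, provided no hyperbolic plane splits off.

In dimension $3+1$, this gives open sets of future complete solutions which never isotropize and which converge to the Nil and Sol geometries.

The same estimate shows that all of these compact manifolds are attractors for the Ricci flow.
\end{abstract}

\maketitle

\section{Introduction}

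A Riemannian metric $g_0$ is an expanding Ricci soliton if, after scaling, its Ricci tensor differs from $-g_0$ by a Lie derivative of $g_0$. Among homogeneous spaces, these metrics are now well understood. Jablonski proved that they evolve under the Ricci flow by automorphisms and that, on solvmanifolds, they are isometric to solvsolitons on completely solvable groups \cite{J1}. He then proved that they are algebraic \cite{J2}, that is,
\begin{equation}\label{eqn: soliton}
Ric=-Id+D
\end{equation}
for a derivation $D$. Finally, B\"ohm and Lafuente proved the Alekseevskii conjecture, so that every one of them is a solvsoliton \cite{BL2}.

Much of the interest in these metrics comes from the expectation that they are the geometries which evolution equations select. For homogeneous Ricci flows this is a theorem \cite{BL1}. Here we drop homogeneity, work on compact quotients, and treat Einstein's equations together with the Ricci flow.

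\subsection*{Self-similar spacetimes}
Let $M$ be a closed manifold of dimension $n\geq 3$. The Einstein--scalar field equations for a Lorentzian metric $g_E$ and a function $\phi$ on $\mathbb R\times M$ are
\begin{equation}\label{eqn: ES}
ric_{g_E}=d\phi\otimes d\phi+\frac{2\mathcal V(\phi)}{n-1}\,g_E,\qquad
\Box_{g_E}\phi=\mathcal V'(\phi),\qquad \mathcal V(\phi)=\mathcal V_0e^{-\lambda\phi}.
\end{equation}
Here $\lambda,\mathcal V_0>0$, and $\mathcal V_0$ can be changed by adding a constant to $\phi$. The critical exponent is $\lambda_c=2/\sqrt{n-1}$. For $\lambda<\lambda_c$ the expansion accelerates and the solutions studied by Ringstr\"om \cite{R1} lose their spatial curvature and anisotropy. We are concerned with $\lambda>\lambda_c$, and we put
$$\sigma=1-\frac{\lambda_c^2}{\lambda^2},\qquad \mathcal V_0=\frac{(n-1)(1-\sigma)}{2\sigma}.$$
For small $\sigma$, a locally homogeneous metric $g_0$ satisfying Eqn.~\ref{eqn: soliton} on one of the manifolds below gives the solution
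\begin{equation}\label{eqn: model}
\hat g_E=-\sigma(n-1-\sigma\tr D)\,dT^2+T^2\,(T^{-\sigma D})^*g_0,\qquad \hat\phi=\frac2\lambda\log T .
\end{equation}
Its scale factors are $T^{1-\sigma d_i}$, where the $d_i$ are the eigenvalues of $D$.

The manifolds we consider are called \emph{soliton bundles}; see Definition \ref{def: bundle}. They are nilmanifold bundles over compact locally symmetric orbifolds of non-positive curvature. They include every compact quotient $\Gamma\backslash S$ of a completely solvable group with a solvsoliton metric. In particular, they include every nilmanifold, of any step, which carries a nilsoliton. The definition excludes a de Rham factor isometric to the hyperbolic plane. Throughout, $k=2n+2$.

\begin{thm}\label{thm: main}
Let $(M^n,g_0)$ be a soliton bundle, $n\geq3$. There exists $\lambda_1>\lambda_c$ with the following property. For $\lambda\in(\lambda_c,\lambda_1)$ and $T_0>0$, the data induced by Eqn.~\ref{eqn: model} at $T=T_0$ have a neighborhood in $H^{k+1}\times H^k$ such that, for all smooth data in this neighborhood which satisfy the constraint equations:
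\begin{enumerate}
\item The maximal globally hyperbolic development $(g_E,\phi)$ is future causally geodesically complete.
\item The future of the initial slice can be identified with $[T_0,\infty)\times M$ in such a way that, for some $c,C>0$,
$$\sum_{j=0}^2T^j\Big(|\nabla^j(g_E-\hat g_{E,\infty})|+|\nabla^j(\phi-\hat\phi)|\Big)\leq CT^{-c}.$$
Here $\hat g_{E,\infty}$ is given by Eqn.~\ref{eqn: model} for a soliton metric $g_\infty$ on $M$ which is locally isometric to $g_0$.
\end{enumerate}
\end{thm}

In (ii), $\nabla$ is the connection of $\hat g_{E,\infty}$, and norms are taken in the Riemannian metric obtained from it by changing the sign of $dT^2$. The soliton can be read off from the late-time geometry: the rescaled shape operators of the slices converge to $Id-\sigma D$.

\begin{cor}\label{cor: 3+1}
Let $M^3$ be a compact quotient of $Nil$ or $Sol$ by a lattice. For all $\lambda>\sqrt2$ sufficiently close to $\sqrt2$, there is a non-empty open set of initial data on $M$ whose developments are future complete and do not isotropize. Their scale factors grow with exponents
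$$\big(1-\tfrac23\sigma,\ 1-\tfrac23\sigma,\ 1-\tfrac43\sigma\big)\ \text{ for }Nil,\qquad (1,\ 1-\sigma,\ 1-\sigma)\ \text{ for }Sol,$$
where $\sigma=1-2/\lambda^2$.
\end{cor}

In dimension $3+1$ the solutions in Eqn.~\ref{eqn: model} are classical, as is their role among spatially homogeneous solutions \cite{KM,CIH}. The point of the corollary is that no symmetry is assumed. The closest earlier stability theorems known to us have isotropic limits. These are the theorem of Andersson and Moncrief on cones over negative Einstein manifolds \cite{AM}, Ringstr\"om's theorem for $\lambda<\lambda_c$ \cite{R1}, and Bernhardt's theorem on decelerating solutions over the flat $3$-torus \cite{Be}; see also \cite{BFW}.

\subsection*{The Ricci flow}
Our estimates are uniform as $\lambda\to\lambda_c$, and in the limit they concern the Ricci flow. Write $g_0(s)=(1+2s)\big((1+2s)^{-D/2}\big)^*g_0$ for the Ricci flow of the soliton.

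\begin{thm}\label{thm: Ricci flow}
Let $(M,g_0)$ be a soliton bundle. The Ricci flow $g(s)$ of any smooth metric sufficiently close to $g_0$ in $H^{k+1}$ exists for all $s\geq0$. Moreover, there are diffeomorphisms $\psi_s$, a soliton metric $g_\infty$ locally isometric to $g_0$, and $c,C>0$ such that, with respect to $g_\infty(s)$,
$$\sum_{j=0}^2 s^{j/2}\,\big|\nabla^j\big(\psi_s^*g(s)-g_\infty(s)\big)\big|\leq Cs^{-c}\qquad\text{for } s\geq1 .$$
\end{thm}

The stability problem for homogeneous solitons was taken up by Guenther, Isenberg and Knopf \cite{GIK}. On the simply-connected spaces it is studied in \cite{JPW,WW}, for perturbations which decay at infinity. On compact collapsing manifolds, earlier results include those of Guzhvina for almost flat metrics \cite{Gu} and of Knopf for locally $\mathbb R^N$-invariant metrics \cite{Kn}; see also \cite{Lo}.

\subsection*{Method}
There are three steps. First, we write the linearized Ricci flow operator as a sum of squares on tensors which are constant along the fibers (Section \ref{sec: linear}). This combines the convexity of the scalar curvature of left-invariant metrics \cite{He} with Bochner formulas of Koiso \cite{Ko} and Matsushima--Murakami \cite{MM}.

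Second, a conformal change turns Eqn.~\ref{eqn: ES} into a Lorentzian quasi-Einstein equation. A variant of DeTurck's trick \cite{DT} then removes the scalar field altogether (Section \ref{sec: reduced}). What remains is a damped wave equation which is a singular perturbation of the Ricci flow. That strongly damped dilaton gravity should follow the Ricci flow is an idea from physics \cite{ST,FHL}. The link between homogeneous solitons and Riemannian quasi-Einstein metrics appears in \cite{HPW}.

Third, we prove an energy estimate which is uniform both in the collapse and in the singular parameter (Section \ref{sec: energy}).

We do not determine $\lambda_1$, and we do not treat locally homogeneous metrics which are not solitons; see Section \ref{sec: examples}.

\section{Preliminaries}\label{sec: prelim}

\subsection*{Soliton bundles}
Let $L$ be a connected reductive Lie group with Cartan decomposition $\mathfrak l=\fk\oplus\fp$, where $\fk=[\fp,\fp]$ and the corresponding connected subgroup $K$ is compact. Let $Y=L/K$ carry an invariant metric which makes it a simply-connected symmetric space of non-positive curvature.

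Let $N$ be a simply-connected nilpotent group with a nilsoliton metric, $Ric_N=-Id+D$. The symmetric derivation $D$ is positive definite \cite{He}, and $D=Id$ if $N$ is abelian. We allow $N$ or $L$ to be trivial.

Suppose $L$ acts on $N$ by automorphisms, with differential $\theta$. We require $\theta(\fk)$ to be skew-symmetric, $\theta(\fp)$ to be symmetric and traceless, and
\begin{equation}\label{eqn: base}
Ric_Y=-Id+B,\qquad\text{where }\ip{BA,A'}=\tr\theta(A)\theta(A').
\end{equation}
Put $G=L\ltimes N$, which is unimodular. Give $G/K$ the invariant metric $g_0$ for which $\fm=\fp\oplus\fn$ is an orthogonal sum, and extend $D$ and $B$ by zero to $\fm$. Then $g_0$ satisfies Eqn.~\ref{eqn: soliton}; this is the construction of Lafuente and Lauret \cite{LL}.

\begin{defin}\label{def: bundle}
A \emph{soliton bundle} is a quotient $M=\Gamma\backslash G/K$ with the metric $g_0$, where $\Gamma$ is a torsion-free cocompact lattice and $\Gamma\cap N$ is cocompact in $N$. We also require that $\theta$ not vanish on any de Rham factor of $Y$ which is a hyperbolic plane.
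\end{defin}

Let $S$ be completely solvable, with a solvsoliton metric and a lattice $\Gamma$. By \cite[Thm.~4.8]{La}, $S$ has the form above with $L$ abelian and $N$ the nilradical. By Mostow's theorem \cite[Thm.~3.3]{Ra}, $\Gamma\cap N$ is cocompact in $N$. Hence $\Gamma\backslash S$ is a soliton bundle.

Set $p=Id-D=-Ric$. If $\mu$ is a skew-symmetric bilinear map and $E$ is an endomorphism, write $E.\mu=E\mu(\cdot,\cdot)-\mu(E\cdot,\cdot)-\mu(\cdot,E\cdot)$. The Ricci tensor of $N$ satisfies $\tr(Ric_NE)=\frac14\ip{E.\mu_N,\mu_N}$, where $\mu_N$ is the bracket of $\fn$. Apply this with $E=z$ and with $E=[z,E']$. We find that every symmetric derivation $z$ of $\fn$ satisfies
\begin{equation}\label{eqn: symmetric derivations}
\tr(pz)=0,\qquad [z,D]=0 .
\end{equation}
In particular, $D$ commutes with $\theta$, and $\tr p^2=\tr p$.

\subsection*{Frames and norms}
We regard tensors on $M$ as $K$-equivariant functions on $\Gamma\backslash G$ and integrate against the invariant probability measure. Let $\{e_i\}$ be an orthonormal basis of $\fm$ with $De_i=d_ie_i$, viewed as left-invariant vector fields. For $\tau\in\mathbb R$, put
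$$E_i=e^{d_i\tau}e_i .$$
These are skew-adjoint operators, and they form an orthonormal frame for the locally isometric metric $g_\tau=(e^{-\tau D})^*g_0$. Their brackets do not depend on $\tau$, and $[\partial_\tau,E_i]=d_iE_i$. The $\fk$-component of a bracket acts algebraically on equivariant functions. Components of tensors always refer to the frame $E_i$.

Let $\mu$ be the $\fm$-component of the bracket on $\fm$, so that $\mu(\fp,\fp)=0$. The connection and curvature of $g_\tau$ are
\begin{equation}\label{eqn: curvature}
\nabla_{E_i}=E_i+\Gamma_i,\qquad R(x,y)=[\Gamma_x,\Gamma_y]-\Gamma_{\mu(x,y)}-\ad[x,y]_\fk,
\end{equation}
where $\Gamma:\fm\to\mathfrak{so}(\fm)$ is obtained from $\mu$ by Koszul's formula. As $\theta(\fp)$ is symmetric and traceless, $\Gamma_A=0$ for $A\in\fp$, and $\sum\Gamma_ie_i=0$.

For a multi-index $I$, let $E_I$ be the corresponding product of the $E_i$. Define $\|u\|_j^2=\sum_{|I|\leq j}\|E_Iu\|_{L^2}^2$ and $\|u\|=\|u\|_0$. The following hold with constants independent of $\tau\geq0$:
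\begin{equation}\label{eqn: Sobolev}
\|u\|_{L^\infty}\leq C\|u\|_n,\qquad \|u\|_j\leq\kappa\|u\|_{j+1}+C_\kappa\|u\|\quad(\kappa>0).
\end{equation}
The first is the Sobolev inequality for $g_0$, as $e^{d_i\tau}\geq1$. The second follows by integration by parts. By the first, the usual estimates for products and for composition with smooth functions hold uniformly in the norms $\|\cdot\|_j$ with $j\geq 2n$.

\subsection*{The quasi-Einstein equation}
Define $m>0$ by
$$\frac{\lambda^2}4=\frac1{n-1}+\frac1m .$$
Then $\sigma=(n-1)/(m+n-1)$ and $\mathcal V_0=m/2$, and $m\to\infty$ as $\lambda\to\lambda_c$. Substitute
\begin{equation}\label{eqn: conformal}
g_E=e^{-2f/(n-1)}g,\qquad\phi=-\lambda f/2 .
\end{equation}
The formulas for a conformal change give
$$ric_{g_E}=ric_g+\nabla^2f+\frac{df\otimes df+(\Box f-|\nabla f|^2)g}{n-1},\qquad
\Box_{g_E}f=e^{2f/(n-1)}(\Box f-|\nabla f|^2).$$
Hence Eqn.~\ref{eqn: ES} is equivalent to
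\begin{equation}\label{eqn: QE}
ric_g+\nabla^2f-\frac1m\,df\otimes df=0,\qquad \Box f-|\nabla f|^2=me^{2f/m}.
\end{equation}

For large $m$, define $\eps>0$ by $\eps^{-2}=m-1+\tr p$. With $t=e^\tau$, consider
\begin{equation}\label{eqn: background}
\hat g=-\eps^{-2}dt^2+t^2g_\tau,\qquad\hat f=-m\tau .
\end{equation}
The slices have shape operator $\eps p/t$ and Ricci operator $-p/t^2$. The normal component of $ric_{\hat g}$ vanishes because $\tr p=\tr p^2$, and its mixed component vanishes because $\dv p=0$. Its tangential part is
$$\big(\eps^2(\tr p-1)-1\big)\,p/t^2=-m\eps^2p/t^2 .$$
On the other hand, $\nabla^2\hat f-\frac1m d\hat f\otimes d\hat f=-\frac mt\nabla^2t$ is tangential and equals $m\eps^2p/t^2$. Also
$$\Box\hat f-|\nabla\hat f|^2=m\eps^2(\tr p-1+m)/t^2=m/t^2 .$$
Thus $(\hat g,\hat f)$ solves Eqn.~\ref{eqn: QE}. With $T=t^{1/\sigma}$, it corresponds to Eqn.~\ref{eqn: model}.

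\section{Linear stability on compact quotients}\label{sec: linear}

Let $\mathcal L=\nabla^*\nabla-2\mathring R$ be the Einstein operator of $g_\tau$ on symmetric $2$-tensors, where
$$\ip{\mathring Rh,h}=\sum_{i,j}\ip{R(e_i,e_j)he_j,he_i}.$$
Let $\fd$ be the space of symmetric derivations $z$ of $\fn$ which commute with $\theta(\fp)$ and satisfy $\tr(z\,\mu(x,\cdot))=0$ for all $x\in\fm$. We extend these by zero on $\fp$ and regard them as constant tensors on $M$. They are divergence-free, since $(\dv z)(x)=\tr(z\,\mu(x,\cdot))$.

\begin{thm}\label{thm: linear}
We have $\mathcal L\fd=0$. There are $\tau_0\geq 0$ and $c>0$ such that
$$\ip{\mathcal Lh,h}_{L^2}\geq c\|h\|_1^2$$
for all $\tau\geq\tau_0$ and all $h$ which are $L^2$-orthogonal to $\fd$.
\end{thm}

We begin with an algebraic identity which does not use the Jacobi identity. Write $R^\mu(x,y)=[\Gamma_x,\Gamma_y]-\Gamma_{\mu(x,y)}$. Note that $\ip{Bx,y}=\tr\big(\mu(x,\cdot)\,\mu(y,\cdot)\big)$ on all of $\fm$.

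\begin{lemma}\label{lemma: squares}
For every symmetric endomorphism $h$ of $\fm$,
$$\sum_i|[\Gamma_i,h]|^2-2\sum_{i,j}\ip{R^\mu(e_i,e_j)he_j,he_i}
=\frac12|h.\mu|^2+\tr(h^2B)+2\sum_l\big(\tr h\,\mu(e_l,\cdot)\big)^2 .$$
\end{lemma}

\begin{proof}
Both sides are independent of the orthonormal basis, so assume $he_i=h_ie_i$. Put $\Gamma_{ijl}=\ip{\Gamma_ie_j,e_l}$. For a triple $(i,j,l)$, abbreviate $x=\Gamma_{ijl}$, $y=\Gamma_{jli}$, $z=\Gamma_{lij}$. Then $\ip{\mu(e_i,e_j),e_l}=x+y$, and
$$\ip{R^\mu(e_i,e_j)e_j,e_i}=\sum_l\big(-\Gamma_{iil}\Gamma_{jjl}-xy+xz+yz\big).$$
Since $\sum_ih_i\Gamma_{iil}=\tr h\,\mu(e_l,\cdot)$, the terms $\Gamma_{iil}\Gamma_{jjl}$ give the last term in the lemma. It remains to show that the sums over all triples of
$$x^2(h_j-h_l)^2-2h_ih_j(xz+yz-xy)$$
and of
$$\tfrac12(x+y)^2(h_l-h_i-h_j)^2-h_i^2(x+y)(x+z)$$
agree. Sum each expression over the three cyclic permutations of $(i,j,l)$. In both, the coefficient of $h_i^2$ becomes $y^2+z^2$, and that of $h_ih_j$ becomes $2(xy-xz-yz-z^2)$.
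\end{proof}

Call a tensor \emph{basic} if its components are constant along the orbits of the right action of $N$ on $\Gamma\backslash G$. Basic tensors are sections of a bundle over the compact orbifold $\Gamma N\backslash G/K$, which is modelled on $Y$. On them, $\mathcal L$ is an elliptic operator independent of $\tau$.

\begin{prop}\label{prop: basic}
On basic tensors, $\mathcal L$ is non-negative and its kernel is $\fd$.
\end{prop}

\begin{proof}
Decompose $h$ into its $\fp$-block $h_\fp$, its $\fn$-block $h_\fn$, and its mixed block $\beta$, which is an $\fn$-valued $1$-form on the base. Indices $a,b$ refer to $\fp$, and $\nabla^Y$ denotes the connection given by the $e_a$. As $\Gamma_a=0$ and $h$ is basic,
$$|\nabla h|^2=|\nabla^Yh_\fp|^2+2|\nabla^Y\beta|^2+|\nabla^Yh_\fn|^2+\sum_i|[\Gamma_i,h]|^2 .$$
The curvature of $\nabla^Y$ is $R^Y(e_a,e_b)=-\ad[e_a,e_b]$, on $\fp$ as well as on $\fn$. By Eqn.~\ref{eqn: curvature}, $R=R^\mu+R^Y$.

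For a bundle-valued $1$-form $\gamma$ on the base, integration by parts gives
$$\int|\nabla^Y\gamma|^2-\sum_{a,b}\ip{R^Y(e_a,e_b)\gamma_b,\gamma_a}=\int|d\gamma|^2+|d^*\gamma|^2-\ip{\gamma\circ Ric_Y,\gamma}.$$
Apply this to $\gamma=\beta$ and to $\gamma=h_\fp$. At each point, let $r_a$ be the eigenvalues of $h_\fp$, and let $K_{ab}\leq0$ be the sectional curvatures of $Y$ in an eigenbasis. Using Lemma \ref{lemma: squares}, we obtain
\begin{align*}
\ip{\mathcal Lh,h}_{L^2}=\int\ &|\nabla^Yh_\fn|^2+2|d\beta|^2+2|d^*\beta|^2-2\ip{\beta\circ Ric_Y,\beta}\\
&+|dh_\fp|^2+|d^*h_\fp|^2-\frac12\sum_{a,b}K_{ab}(r_a+r_b)^2\\
&+\frac12|h.\mu|^2+\tr(h^2B)+2\sum_l\big(\tr h\,\mu(e_l,\cdot)\big)^2 .
\end{align*}
Every term is non-negative, and all vanish for $h\in\fd$.

Conversely, suppose that all terms vanish. Then $h$ vanishes on the image of $B$. By Eqn.~\ref{eqn: base}, this image contains the flat factor of $Y$. As $Ric_Y$ is negative definite on the other factors, $\beta=0$.

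Suppose $h_\fp$ has an eigenvalue $r\neq0$ at some point, and let $\fp_{\pm r}\subset\ker B$ be the eigenspaces for $\pm r$. Two eigenvectors commute unless their eigenvalues sum to zero. So $\fp_r$ and $\fp_{-r}$ are abelian, and their sum commutes with its orthogonal complement. This sum is therefore tangent to a product of non-flat de Rham factors on which $\theta$ vanishes, and its dimension is at most twice its rank. The dimension of a symmetric space of non-compact type is its rank plus the sum of the multiplicities of its positive roots. Hence these factors are hyperbolic planes, contrary to Definition \ref{def: bundle}. Thus $h_\fp=0$.

Finally, $h_\fn$ is annihilated by $\fp$ and $\fn$, which generate the Lie algebra of $G$, so it is constant. The last line of the formula shows that it lies in $\fd$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: linear}]
Averaging over the compact orbits of $N$ is the orthogonal projection onto basic tensors. It commutes with the $E_i$, because $N$ is normal, and hence with $\mathcal L$. So we may treat basic tensors and tensors of average zero separately. For basic tensors, use Proposition \ref{prop: basic} and ellipticity on the compact base.

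In general, $\ip{\mathcal Lh,h}_{L^2}\geq\frac12\sum\|E_ih\|^2-C\|h\|^2$. If $h$ has average zero, the Poincar\'e inequality on the orbits gives $\|h\|^2\leq Ce^{-2d\tau}\sum\|E_ih\|^2$, where $d>0$ is the least eigenvalue of $D$ on $\fn$. The claim follows for large $\tau$.
\end{proof}

\section{The reduced equation}\label{sec: reduced}

\subsection*{Removing the scalar field}
We replace $\nabla f$ in Eqn.~\ref{eqn: QE} by an arbitrary vector field $X$, identified with its dual $1$-form:
\begin{equation}\label{eqn: X}
ric_g+\frac12 L_Xg-\frac1m\,X\otimes X=0 .
\end{equation}
The next lemma shows that nothing is lost. When $X$ is a gradient, the identity in its proof is the one of Kim and Kim \cite{KK}.

\begin{lemma}\label{lemma: gradient}
Let $(g,X)$ solve Eqn.~\ref{eqn: X} on $[\tau_1,\tau_2)\times M$, with spacelike Cauchy slices. Let $(\tilde g,\tilde f)$ solve Eqn.~\ref{eqn: QE} near the initial slice. Suppose that $g$ and $\tilde g$ induce the same metric and second fundamental form on this slice, and that $X$ and $d\tilde f$ have the same tangential and normal components there. Then $X=df$, where $(g,f)$ solves Eqn.~\ref{eqn: QE} with the initial data of $(\tilde g,\tilde f)$.
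\end{lemma}

\begin{proof}
Put $\Omega=dX$ and $\rho=\dv X-|X|^2$. Eqn.~\ref{eqn: X} reads
$$ric_{\alpha\beta}=-\nabla_\beta X_\alpha-\tfrac12\Omega_{\alpha\beta}+\tfrac1mX_\alpha X_\beta .$$
The contracted Bianchi identity then gives
\begin{equation}\label{eqn: Bianchi}
d\rho-\frac2m\rho X=\Big(1+\frac2m\Big)\iota_X\Omega-\dv\Omega .
\end{equation}
Take the exterior derivative, and use Eqn.~\ref{eqn: Bianchi} again to express $d\rho\wedge X$ in terms of $\Omega$ and $\nabla\Omega$. Since $d\Omega=0$, the result is a homogeneous linear wave equation for $\Omega$.

Let $\nu$ be the unit normal of the initial slice. The tangential covariant derivatives of $X$ there agree with those of $d\tilde f$. By the Gauss and Codazzi equations, $ric(\nu,\cdot)|_{TM}$ and $ric(\nu,\nu)+\tr_{TM}ric$ depend only on the induced data. Comparing Eqns.~\ref{eqn: QE} and \ref{eqn: X} in these components shows that $\nabla_\nu X$ also agrees with $\nabla_\nu d\tilde f$.

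Hence $\Omega=0$ and $\rho=me^{2\tilde f/m}$ on the slice. The tangential part of Eqn.~\ref{eqn: Bianchi}, together with $d\Omega=0$, now gives $\nabla_\nu\Omega=0$ there. Therefore $\Omega\equiv0$.

As $X$ is exact on the initial slice, $X=df$ with $f=\tilde f$ on that slice. By Eqn.~\ref{eqn: Bianchi}, $\rho e^{-2f/m}$ is constant, so it equals $m$.
\end{proof}

\subsection*{The gauge}
Put $F_0=\eps\partial_\tau$ and $F_i=E_i$, and denote $\partial_\tau$ by a prime. We write a Lorentzian metric as $g(F_\alpha,F_\beta)=t^2q_{\alpha\beta}$. For $\hat g$, we have $q=\eta=\mathrm{diag}(-1,1,\dots,1)$. Parametrize the matrices near $\eta$ by symmetric matrices $U$ via
$$q_{00}=-1+U_{00},\qquad q_{0i}=U_{0i},\qquad(q_{ij})=\exp(U_{ij}).$$
We regard $\fd$ as a subspace of the spatial block, and let $\pi$ be the pointwise orthogonal projection onto it.

If $U=z\in\fd$, then $g$ is the locally isometric copy of $\hat g$ obtained from the automorphism $e^{z/2}$ of $G$; here we use that $z$ commutes with $\theta$ and $D$. In particular, $(g,\hat f)$ solves Eqn.~\ref{eqn: QE}, and the gradient of $\hat f$ is
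$$X_0=m\eps\,t^{-2}F_0 .$$

Let $W=\tr_g(\nabla^g-\nabla^{\hat g})$ be DeTurck's vector field. We have $[F_0,F_i]=\eps d_iF_i$ and $F_0\log t=\eps$. Hence
$$W=t^{-2}\,W^\alpha(\eps,U,FU)\,F_\alpha,$$
where the $W^\alpha$ are smooth in all arguments, also at $\eps=0$. Define
$$H=t^{-2}\,W^\alpha(\eps,\pi U,0)\,F_\alpha .$$
The linearization of $W$ at $\hat g$ is $h\mapsto\dv h-\frac12d\tr h$. For $h=z\in\fd$, its tangential part is a multiple of the spatial divergence of $z$, and its normal part is a multiple of $\tr(pz)$. Both vanish, by the definition of $\fd$ and Eqn.~\ref{eqn: symmetric derivations}. So the components of $H$ vanish to second order at $U=0$.

The \emph{reduced equation} is Eqn.~\ref{eqn: X} with
\begin{equation}\label{eqn: gauge}
X=X_0-W+H .
\end{equation}
It is an equation for $U$ alone, and every small $z\in\fd$ is a stationary solution.

Let $\bL$ be the operator which acts on $U_{00}$, $(U_{0i})$ and $(U_{ij})$ by
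\begin{equation}\label{eqn: bold L}
\bL=(\nabla^*\nabla+2)\oplus(\nabla^*\nabla+1)\oplus\mathcal L .
\end{equation}
Write $\bL=-\sum E_i^2-\bL_1$. The operator $\bL_1$ is of first order in the $E_i$, with constant coefficients, and $\bL_1\fd=0$.

\begin{prop}\label{prop: reduced}
The reduced equation has the form
\begin{equation}\label{eqn: reduced}
q^{\alpha\beta}F_\alpha F_\beta U-U'+\bL_1U=\mathcal R(\eps,U,FU),
\end{equation}
where $\mathcal R$ is smooth near the origin, and
\begin{enumerate}
\item $\mathcal R(\eps,z,0)=0$ for small $z\in\fd$,
\item the differential of $\mathcal R(0,\cdot,\cdot)$ at the origin is zero.
\end{enumerate}
\end{prop}

\begin{proof}
Multiply Eqn.~\ref{eqn: X} by $-2$. As usual, the components of $-2\,ric_g+L_Wg$ are $q^{\alpha\beta}F_\alpha F_\beta q$ plus a smooth function of $(\eps,q,Fq)$. At $\eps=0$, this is the expression for the product background $-ds^2+g_\tau$, with $\tau$ frozen and $F_0=\partial_s$. Its linearization is then the Lichnerowicz Laplacian of the product. On the blocks $a=U_{00}$, $b=(U_{0i})$ and $h=(U_{ij})$, this is $-F_0^2$ plus, respectively,
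\begin{equation}\label{eqn: Lich}
-\nabla^*\nabla a,\qquad-\nabla^*\nabla b+pb,\qquad-\mathcal Lh+ph+hp .
\end{equation}

Next, put $p_i=1-d_i$ and $p_0=1$. A direct computation shows that the components of $-L_{X_0}g+\frac2mX_0\otimes X_0$ are
\begin{equation}\label{eqn: drift}
-m\eps^2\Big(q_{\alpha\beta}'+(p_\alpha+p_\beta)q_{\alpha\beta}-2\delta^0_\alpha q_{0\beta}-2\delta^0_\beta q_{0\alpha}-2q_{0\alpha}q_{0\beta}\Big).
\end{equation}
Here $m\eps^2=1+(1-\tr p)\eps^2$, so $m\eps^2q'=q'+(1-\tr p)\eps F_0q$. At $\eps=0$, the linearization of Eqn.~\ref{eqn: drift} on the three blocks is
$$-a'-2a,\qquad-b'-b-pb,\qquad-h'-ph-hp .$$
Adding this to Eqn.~\ref{eqn: Lich} gives $-U'-\bL U$.

Two kinds of terms remain. The term $L_Hg$ is a smooth function of $(\eps,U,FU)$ which vanishes to second order in $(U,FU)$. The rest of $\frac2mX\otimes X$ is $\eps$ times a smooth function of $(\eps,U,FU)$. Passing from $q$ to $U$ preserves the form of the terms $q^{\alpha\beta}F_\alpha F_\beta q-q'$, up to terms quadratic in $FU$. This proves Eqn.~\ref{eqn: reduced} and (ii). Part (i) holds because $z$ is a solution and $\bL_1z=0$.
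\end{proof}

\begin{remark*}
Eqn.~\ref{eqn: reduced} makes sense for $\eps=0$, with $F_0=0$. In that case the condition $U_{0\alpha}=0$ is preserved, and the equation says that the spatial metric $\gamma=t^2q$ satisfies
\begin{equation}\label{eqn: RDT}
\partial_s\gamma=-2\,ric_\gamma+L_{W-H}\gamma,\qquad 1+2s=t^2 .
\end{equation}
This is the Ricci flow, up to diffeomorphisms.
\end{remark*}

\section{The energy estimate}\label{sec: energy}

Let $z(\tau)\in\fd$ be the $L^2$-projection of $U$ onto the constant tensors in $\fd$, and let $v=U-z$. Note that $E_iU=E_iv$. Define
$$\cX^2=\|v\|_{k+1}^2+\eps^2\|U'\|_k^2,\qquad \cD^2=\|v\|_{k+1}^2+\|U'\|_k^2 .$$
For $\eps\leq1$, we have $\|FU\|_k\leq C\cX\leq C\cD$.

\begin{thm}\label{thm: energy}
There are $\eps_0,\delta_0,c,C>0$ with the following property. Let $0\leq\eps\leq\eps_0$ and $\tau_1\geq\tau_0$. Let $U$ be a smooth solution of Eqn.~\ref{eqn: reduced} with $|z|+\cX\leq\delta_0$ at $\tau=\tau_1$. Then $U$ exists for all $\tau\geq\tau_1$, and there is $z_\infty\in\fd$ with
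$$\cX(\tau)+|z(\tau)-z_\infty|\leq C\cX(\tau_1)\,e^{-c(\tau-\tau_1)} .$$
\end{thm}

\begin{proof}
We work on an interval on which $|z|+\cX\leq\delta$, where $\delta$ is small. Constants below are independent of $\eps$, $\delta$ and $\tau$.

\subsection*{The commuted equation}
By Proposition \ref{prop: reduced} (i),
$$\mathcal R(\eps,U,FU)=\Big(\int_0^1d\mathcal R(\eps,z+rv,rFU)\,dr\Big)(v,FU),$$
where the differential is taken in the last two arguments. By (ii), the integral has $\|\cdot\|_k$-norm at most $C(\eps+\delta)$. Therefore
\begin{equation}\label{eqn: R small}
\|\mathcal R\|_k\leq C(\eps+\delta)\cD .
\end{equation}
Put $A=-q^{00}$, which is close to $1$, and
$$\mathcal P=\eps^2A\,\partial_\tau^2+\partial_\tau-2\eps q^{0i}E_i\partial_\tau-q^{ij}E_iE_j .$$
Then Eqn.~\ref{eqn: reduced} becomes
\begin{equation}\label{eqn: P}
\mathcal PU=\bL_1v+\eps\sum_i d_iq^{0i}E_iv-\mathcal R .
\end{equation}
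Solving this for $\eps^2U''$, we see that
\begin{equation}\label{eqn: second derivatives}
\|F_\alpha F_\beta U\|_{k-1}\leq C\cD\qquad\text{for all }\alpha,\beta .
\end{equation}

For $|I|\leq k$, put $U_I=E_IU$. Apply $E_I$ to Eqn.~\ref{eqn: P}. The terms in which a derivative falls on a coefficient of $\mathcal P$ are bounded in $L^2$ by
$$C\sum_i\|E_iq\|_{k-1}\sum_{\alpha,\beta}\|F_\alpha F_\beta U\|_{k-1}+C\eps\cD\leq C(\eps+\delta)\cD .$$
Now reorder the derivatives, using the constant brackets of the $E_i$ and $\partial_\tau$. The commutators with $\partial_\tau$ and $q^{ij}E_iE_j$ are bounded by $C\|v\|_{k+1}$. The other commutators carry a factor $\eps$ and are bounded by $C\eps\cD$. Thus
\begin{equation}\label{eqn: commuted}
\|\mathcal PU_I\|\leq C\|v\|_{k+1}+C(\eps+\delta)\cD .
\end{equation}
We shall also use the following, the first two of which come from Eqn.~\ref{eqn: Sobolev}:
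$$|E_iq|\leq C\delta,\qquad|q'|\leq C\cD,\qquad\|U_I'-E_IU'\|\leq C\|v\|_k .$$

\subsection*{Three energies}
Define
\begin{align*}
\cE_1&=\frac12\sum_{|I|\leq k}\int\eps^2A|U_I'|^2+q^{ij}\ip{E_iU_I,E_jU_I},\\
\cE_2&=\sum_{1\leq|I|\leq k}\int\frac12|U_I|^2+\eps^2A\ip{U_I,U_I'},\\
\cE_3&=\int\frac12|v|^2+\eps^2A\ip{v,U'} .
\end{align*}

Pair $\mathcal PU_I$ with $U_I'$ and integrate by parts. The terms containing $q'$ are at most $C\cD\cX^2\leq C\delta\cD^2$. Those containing $E_iq$ are at most $C\delta\cD^2$. The commutator $[\partial_\tau,E_i]$ contributes at most $C\|v\|_{k+1}^2$. By Eqn.~\ref{eqn: commuted} and Cauchy's inequality,
\begin{equation}\label{eqn: E1}
\cE_1'\leq-\frac14\|U'\|_k^2+C\|v\|_{k+1}^2+C(\eps+\delta)\cD^2 .
\end{equation}

Next, pair $\mathcal PU_I$ with $U_I$, for $1\leq|I|\leq k$. The term $\eps^2A|U_I'|^2$ and the term coming from $\eps q^{0i}E_iU_I'$ contribute at most $C\eps\cD^2$. Hence
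$$\cE_2'\leq-\sum_{1\leq|I|\leq k}\sum_i\|E_iU_I\|^2+C\|v\|_{k+1}\|v\|_k+C(\eps+\delta)\cD^2 .$$
By the interpolation inequality in Eqn.~\ref{eqn: Sobolev},
\begin{equation}\label{eqn: E2}
\cE_2'\leq-\frac12\|v\|_{k+1}^2+C\|v\|^2+C(\eps+\delta)\cD^2 .
\end{equation}

Lastly, pair Eqn.~\ref{eqn: P} with $v$. Since $z'\in\fd$ is $L^2$-orthogonal to $v$, we have $\int\ip{v,v'}=\int\ip{v,U'}$. Together with Eqn.~\ref{eqn: R small}, this gives
$$\cE_3'\leq-\ip{\bL v,v}_{L^2}+C(\eps+\delta)\cD^2 .$$
By Eqn.~\ref{eqn: bold L} and Theorem \ref{thm: linear},
\begin{equation}\label{eqn: E3}
\cE_3'\leq-c\|v\|^2+C(\eps+\delta)\cD^2 .
\end{equation}

\subsection*{Closing the estimate}
Let $\cE=\cE_1+\Lambda_2\cE_2+\Lambda_3\cE_3$. Choose $\Lambda_2$ large, then $\Lambda_3$ large, and then $\eps_0$ and $\delta$ small. By Eqns.~\ref{eqn: E1}--\ref{eqn: E3},
$$\cE'\leq-c\,\cD^2 .$$
The cross terms in $\cE_2$ and $\cE_3$ are at most $C\eps\cX^2$, so $\cE$ is uniformly equivalent to $\cX^2$. As $\cX\leq\cD$, there is $c'>0$ such that
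$$e^{2c'(\tau-\tau_1)}\cX(\tau)^2+\int_{\tau_1}^\tau e^{2c'(r-\tau_1)}\cD(r)^2\,dr\leq C\cX(\tau_1)^2 .$$
Since $|z'|\leq\cD$, the Cauchy--Schwarz inequality shows that the total variation of $z$ after time $\tau$ is at most $C\cX(\tau_1)e^{-c'(\tau-\tau_1)}$.

If $\delta_0$ is small compared with $\delta$, these bounds give $|z|+\cX\leq\delta/2$, so our assumption persists for as long as the solution exists. For $\eps>0$, they bound $U$ in $C^2$ on finite time intervals and keep $q$ close to $\eta$. The solution therefore continues, by the standard continuation criterion for quasilinear wave equations (see \cite[Ch.~9]{R2}). For $\eps=0$, the equation is uniformly parabolic and the same bounds give continuation.
\end{proof}

\section{Completeness and asymptotics}\label{sec: proofs}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Choose $\lambda_1$ so that $\eps\leq\eps_0$ and $\sigma\max d_i<1$ for $\lambda\in(\lambda_c,\lambda_1)$, and fix such a $\lambda$. Constants may now depend on $\lambda$.

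Convert the given data into data for Eqn.~\ref{eqn: QE} by Eqn.~\ref{eqn: conformal}. As they satisfy the constraints, they are induced by a local solution $(\tilde g,\tilde f)$.

We choose data for the reduced equation as follows. Take $q_{00}=-1$ and $q_{0i}=0$, and determine $q_{ij}$ and $q_{ij}'$ from the metric and the second fundamental form. On the initial slice, the lowered components of $W$ are $-\frac12F_0q_{00}$ and $-F_0q_{0i}$, plus terms which are already determined. So there is a unique choice of $q_{0\alpha}'$ for which the field in Eqn.~\ref{eqn: gauge} has the same components as $d\tilde f$. The resulting $(U,U')$ tend to zero in $H^{k+1}\times H^k$ as the data approach those of the model.

By continuous dependence on the data, the solution exists and stays small up to a fixed time $\tau_1\geq\tau_0$. Theorem \ref{thm: energy} then gives a global solution. By Lemma \ref{lemma: gradient}, $X=df$, and $(g,f)$ solves Eqn.~\ref{eqn: QE} with the given data.

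Since $\cD\leq\cX/\eps$, Theorem \ref{thm: energy} and Eqns.~\ref{eqn: Sobolev} and \ref{eqn: second derivatives} show that $U-z_\infty$, $FU$ and $FFU$ are $O(e^{-c\tau})$, uniformly on $M$. The field $H-W$ vanishes when $U=z_\infty$. So by Eqn.~\ref{eqn: gauge}, the first and second $F$-derivatives of $f-\hat f$ are $O(e^{-c\tau})$. It follows that
$$me^{2(f-\hat f)/m}=t^2(\Box f-|\nabla f|^2)=m+O(e^{-c\tau}),$$
and so $f-\hat f=O(e^{-c\tau})$ as well. Returning to $g_E$ and $\phi$, we obtain the estimate in (ii) with $g_\infty=(e^{z_\infty/2})^*g_0$.

For the metric $\hat g_{E,\infty}$, the Hessian of $T$ is a negative multiple of the second fundamental form of the slices. It is negative semi-definite, because $1-\sigma d_i>0$. Consider an affinely parametrized, future-directed causal geodesic of $g_E$. By the estimate in (ii), its velocity has norm at most $C\dot T$, and
$$\ddot T=\nabla^2_{g_E}T(\text{velocity},\text{velocity})\leq CT^{-1-c}\,\dot T^2 .$$
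Integrating $d\log\dot T/dT\leq CT^{-1-c}$ shows that $\dot T$ is bounded. Thus, on a bounded parameter interval, the geodesic and its velocity stay in a compact set, and the geodesic is future complete.

The region we have constructed is globally hyperbolic, so it embeds in the maximal development. Every point to the future of the initial slice lies on a timelike geodesic issuing from that slice, and such geodesics never leave our region. The region is therefore the entire future of the slice. This proves (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Ricci flow}]
Solve Eqn.~\ref{eqn: RDT} with the given initial metric. By continuous dependence, the solution stays close to $g_0(s)$ until $\tau=\tau_0$. Theorem \ref{thm: energy} with $\eps=0$ then gives a global solution, with the stated estimate for $g_\infty=(e^{z_\infty/2})^*g_0$. Its pullback by the flow of $H-W$ is the Ricci flow.
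\end{proof}

\section{Examples and questions}\label{sec: examples}

\begin{example}
For $Nil$, the normalized soliton has $Ric=\mathrm{diag}(-\frac13,-\frac13,\frac13)$, so $D=\mathrm{diag}(\frac23,\frac23,\frac43)$. For $Sol$, it has $Ric=\mathrm{diag}(-1,0,0)$, so $D=\mathrm{diag}(0,1,1)$. In both cases $Id-\sigma D$ is not a multiple of the identity, and Corollary \ref{cor: 3+1} follows from Theorem \ref{thm: main}. The theorem also applies to flat tori, where $D=Id$, and to closed hyperbolic manifolds of dimension at least three, where $D=0$.
\end{example}

\begin{example}
Let $F$ be a totally real number field of degree $r+1\geq2$. Its totally positive units act on its ring of integers, and the semi-direct product is a lattice in $\mathbb R^r\ltimes\mathbb R^{r+1}$. The quotient is a soliton bundle of dimension $2r+1$. The base directions expand linearly and the fiber expands like $T^{1-\sigma}$.
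\end{example}

\begin{example}
Let $L$ be a connected linear semi-simple group without compact factors. Let $\Lambda<L$ be a torsion-free cocompact lattice which preserves a lattice in a faithful representation $V$ of $L$. Give $V$ an inner product compatible with the Cartan decomposition. Give $L/K$ the metric $\tr\theta(\cdot)\theta(\cdot)-ric$, where $ric$ is the common Ricci tensor of its invariant metrics. Then Eqn.~\ref{eqn: base} holds, and the associated torus bundle over $\Lambda\backslash L/K$ is a soliton bundle. Hyperbolic plane factors are allowed here, since $\theta$ is faithful.
\end{example}

When a hyperbolic plane does split off, the kernel in Proposition \ref{prop: basic} can contain Teichm\"uller deformations, which are not constant tensors. Our proof does not cover this case. Nor does it cover geometries such as $\widetilde{SL_2\mathbb R}$, which carry no invariant soliton \cite{J1}.

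\begin{question}
Is every closed aspherical locally homogeneous manifold an attractor for Eqn.~\ref{eqn: ES} when $\lambda$ is slightly larger than $\lambda_c$? For a given soliton bundle, what is the largest possible $\lambda_1$?
\end{question}

\end{document}
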